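\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\Hs}{\mathrm H}
\newcommand{\D}{\mathrm D}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\supp}{\operatorname{supp}}
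\newcommand{\id}{\operatorname{id}}
\newcommand{\defi}[1]{{\upshape\bfseries #1}}

\title{Shapes and integrality in Boij--S\"oderberg theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boij--S\"oderberg theory determines Betti tables of finite length modules, and cohomology tables of vector bundles, up to a rational multiple. We solve the integral problem asymptotically for every shape, that is, for every choice of the positions in which a table may be nonzero. The tables of a given shape generate the full lattice of integer solutions of the evident linear equations, and every lattice point far enough inside their cone is itself a table. In particular, all large lattice points are realized on each ray whose Boij--S\"oderberg chain has no gaps. The results hold over any field.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Bbbk$ be a field and $S=\Bbbk[x_1,\dots,x_m]$. Eisenbud and Schreyer \cite{ES} described the cone spanned by the Betti tables of finite length graded $S$-modules, and the cone spanned by the cohomology tables of vector bundles on $\PP^n_\Bbbk$. They left open which lattice points of these cones are actual tables. We answer this question asymptotically, for each pattern of zeros.

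The \defi{support} of a table is the set of positions of its nonzero entries. A \defi{Betti shape} is the support of the Betti table of a nonzero finite length module. A \defi{cohomology shape} is the support of the cohomology table of a nonzero vector bundle. For a shape $U$, let $C_U$ be the rational cone spanned by the tables supported in $U$. Let $\Lambda_U$ be the lattice of integer arrays supported in $U$ that satisfy the evident linear equations. For Betti tables, these say that $(1-z)^m$ divides $\sum(-1)^i\beta_{i,j}z^j$. For cohomology tables, they say that $\sum_i(-1)^i\gamma_{i,t}$ is a polynomial in $t$ of degree at most $n$.

\begin{thm}\label{thm:betti}
Let $U$ be a Betti shape. The Betti tables of finite length modules supported in $U$ generate $\Lambda_U$. Moreover, one such table $\beta_0$ has the property that $\beta_0+\beta$ is the Betti table of a finite length module for every $\beta\in C_U\cap\Lambda_U$.
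\end{thm}

\begin{thm}\label{thm:cohom}
Let $U$ be a cohomology shape. The cohomology tables of vector bundles supported in $U$ generate $\Lambda_U$. Moreover, one such table $\gamma_0$ has the property that $\gamma_0+\gamma$ is the cohomology table of a vector bundle for every $\gamma\in C_U\cap\Lambda_U$.
\end{thm}

Every point of either cone is a positive combination of pure or supernatural tables along a unique chain \cite[Theorems 0.2 and 0.5]{ES}. Two consecutive degree sequences $d\prec d'$ of the chain form a \defi{gap} if $d'_i\ge d_{i+1}$ for some $i$. Two consecutive root sequences $f\prec f'$ form a gap if $f'_j\ge f_j+2$ for some $j$.

\begin{cor}\label{cor:rays}
Let $\theta$ be an integer point of either cone whose chain has no gaps. Then $c\theta$ is the table of a finite length module, respectively of a vector bundle, for all integers $c\gg0$.
\end{cor}

The case of a chain of degree sequences with a single member is a conjecture of Eisenbud, Fl\o ystad and Weyman \cite[Conjecture 6.1]{EFW}. They observed that it holds for many degree sequences, by comparing their constructions with that of \cite{ES}. For general rays, the earlier results are mainly obstructions. Erman \cite{Erman} proved that the monoid of Betti tables in a bounded range is finitely generated, and found many lattice points that it misses. Further obstructions for small points appear in \cite{BHW,JLS}. Eisenbud, Erman and Schreyer \cite{EES} constructed, for each prime $p$, an integer point $\theta$ of the cone such that $c\theta$ is a Betti table only when $p\mid c$. Thus the hypothesis on gaps cannot be dropped.

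The pure case does not control the general one. Take $m=3$ and
\[
U=\{(0,0),\ (1,2),\ (1,7),\ (2,4),\ (2,8),\ (3,5),\ (3,10)\},
\]
the shape of the chain $(0,2,4,5)\prec(0,2,4,10)\prec(0,2,8,10)\prec(0,7,8,10)$. On $\Lambda_U$ we have $\beta_{3,5}\equiv\beta_{1,7}\pmod 2$. No degree sequence uses both of these positions, so both entries are even for every module with a pure resolution supported in $U$. However, $\Lambda_U$ contains the array with nonzero entries
\[
(\beta_{0,0},\beta_{1,2},\beta_{2,4},\beta_{3,5},\beta_{1,7})=(6,17,15,1,3).
\]
Theorem~\ref{thm:betti} therefore gives a module of shape $U$ for which both entries are odd. Such a module must carry a congruence from one end of the chain to the other.

Our starting point is the method of Berkesch, Erman, Kummini and Sam \cite{BEKS}. They showed that the partial orders of Boij--S\"oderberg theory are detected by nonzero homomorphisms. To do so, they built objects of different types on a single product of projective lines, where morphisms come from maps of line bundles. We use the same product, but we study all $\Ext$ groups among these line bundles, modulo the supernatural bundles of one type $f$. In the quotient category, the line bundles of the neighboring types have no higher $\Ext$ groups (Theorem~\ref{thm:product}). As a result, arbitrary linear maps on cohomology at the roots of $f$ are induced by morphisms (Theorem~\ref{thm:lift}). This lets us build bundles whose tables are correct except for an error at those roots. A second step, based on lifting idempotents, moves the error along the chain until it can be cancelled.

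We borrow several general tools: Tate resolutions \cite{EFS}, Bondarko's weight structures \cite{Bondarko}, and silting reduction \cite{IY}. The induction in Lemma~\ref{lem:reg} is modeled on the regularity arguments for Veronese subrings in \cite{ERT}.

\subsection*{Outline}
Section~\ref{sec:shapes} reduces Theorem~\ref{thm:cohom} to its first assertion, and Section~\ref{sec:modules} deduces the results on modules. Section~\ref{sec:product} treats line bundles on $(\PP^1)^n$. In Section~\ref{sec:morphisms} we push them forward to construct morphisms on $\PP^n$, and in Section~\ref{sec:bundles} we construct the bundles. Section~\ref{sec:remarks} records what remains open.

\section{Shapes and root sequences}\label{sec:shapes}

Fix $n\ge1$, and let $\D$ be the bounded derived category of coherent sheaves on $\PP^n$. The table $\gamma(V)$ of $V\in\D$ has the entry $\dim\Hs^i(V(t))$ in position $(i,t)$. We call $i$ the row and $t$ the column. We write $[i,t]$ for the array whose only nonzero entry is a $1$ in that position. Hilbert polynomials identify $K_0(\PP^n)$ with the lattice $\Int_n$ of integer-valued polynomials of degree at most $n$. A coherent sheaf whose table is supported in a cohomology shape is a vector bundle, since its very negative twists have only top cohomology.

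A \defi{root sequence} is a sequence of integers $f=(f_1>\dots>f_n)$, which we also view as a set. Root sequences are ordered termwise by $\preceq$. For $t\in\ZZ$, put
\[
i_f(t)=\#\{j\mid f_j>t\},\qquad P_f(t)=\prod_j(t-f_j),\qquad \supp f=\{(i_f(t),t)\mid t\notin f\}.
\]
Let $\gamma_f$ have the entry $|P_f(t)|$ in position $(i_f(t),t)$ and zeros elsewhere. A bundle is \defi{supernatural of type $f$} if its table is a positive multiple of $\gamma_f$. Such bundles exist for every $f$, and the table of any bundle is a positive rational combination of the $\gamma_f$ along a chain \cite[Theorems 0.4 and 0.5]{ES}.

\begin{definition}
An \defi{elementary step} $f\to f'$ replaces a root $\alpha\in f$ by an integer $\beta\notin f$, where $\alpha<\beta$ and all integers strictly between $\alpha$ and $\beta$ lie in $f$.
\end{definition}

For such a step, $i_{f'}(t)=i_f(t)+1$ when $\alpha\le t<\beta$, and $i_{f'}(t)=i_f(t)$ otherwise. The support loses the position $(i_f(\beta),\beta)$ and gains $(i_f(\alpha)+1,\alpha)$.

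\begin{lemma}\label{lem:steps}
Let $f\preceq g$. There is a sequence of elementary steps from $f$ to $g$ whose members have supports with union $\supp f\cup\supp g$. Suppose also that $g_j\le f_j+1$ for all $j$. Then, for $c,c'>0$, the table $c\gamma_f+c'\gamma_g$ is a positive combination of supernatural tables that include all members of this sequence.
\end{lemma}

\begin{proof}
The map $t\mapsto t+i_f(t)$ is an increasing bijection $\ZZ\smallsetminus f\to\ZZ$. Write $e\mapsto t_e(f)$ for its inverse, so that $\supp f=\{(e-t_e(f),t_e(f))\}$. The sequences $(t_e)$ that arise are the strictly increasing ones with $t_e=e$ for $e\gg0$ and $t_e=e-n$ for $e\ll0$. Moreover, $f\preceq g$ if and only if $t_e(g)\le t_e(f)$ for all $e$. Replace the terms $t_e(f)$ by $t_e(g)$ one at a time, in increasing order of $e$. Each nontrivial replacement is an elementary step, which proves the first assertion.

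The second hypothesis says that $t_{e-1}(f)<t_e(g)$ for all $e$. Then each column contains at most one position of $\supp f\cup\supp g$, and the nondegenerate intervals $[\alpha_r,\beta_r]$ among the $[t_e(g),t_e(f)]$ are disjoint. For some polynomial $Q$, we have $P_f=Q\prod(t-\alpha_r)$ and $P_g=Q\prod(t-\beta_r)$. A change of sign on each interval gives
\[
cP_f+c'P_g=(c+c')\,Q\prod_r(t-\rho_r),\qquad \alpha_r<\rho_r<\beta_r.
\]
Write $t-\rho_r$ as a positive combination of $t-\alpha_r$ and $t-\beta_r$, and expand. Every root sequence obtained by mixing the terms $t_e(f)$ and $t_e(g)$ appears with a positive coefficient.
\end{proof}

Thus each cohomology shape $U$ has the form
\begin{equation}\label{eq:chain}
U=\supp f^0\cup\dots\cup\supp f^N,\qquad\text{with elementary steps } f^0\to f^1\to\dots\to f^N.
\end{equation}
Each step adds one new position. An element of $\Lambda_U\otimes\QQ$ supported in $\supp f^0$ is a multiple of $\gamma_{f^0}$. Hence the $\gamma_{f^s}$ span $\Lambda_U\otimes\QQ$.

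Most of the paper is devoted to the following statement.

\begin{thm}\label{thm:lattice}
For every cohomology shape $U$, the tables of vector bundles supported in $U$ generate $\Lambda_U$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:cohom} and Corollary~\ref{cor:rays} for bundles, given Theorem~\ref{thm:lattice}]
The cone $C_U$ is spanned by finitely many tables of supernatural bundles. So there is a finite set $R\subset\Lambda_U$ such that each $\gamma\in C_U\cap\Lambda_U$ is the sum of an element of $R$ and the table of a bundle. Write each $r\in R$ as $\gamma(V_r)-\gamma(V'_r)$, where both bundles have tables supported in $U$. Then $\gamma_0=\sum_r\gamma(V'_r)$ has the required property.

Now let $\theta$ have no gaps, and let $U$ be its support. Refine its chain by Lemma~\ref{lem:steps}. Then $\theta-\epsilon\sum_s\gamma_{f^s}\in C_U$ for small rational $\epsilon>0$, so $\theta$ is an interior point of $C_U$. Therefore $c\theta-\gamma_0\in C_U\cap\Lambda_U$ for $c\gg0$.
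\end{proof}

\section{From vector bundles to modules}\label{sec:modules}

We pass to modules by pushing forward a twisted Koszul complex, as in \cite[\S5]{ES} and \cite[\S3]{BEKS}. The length of the complex is chosen to suit one prime at a time.

\begin{proof}[Proof of Theorem~\ref{thm:betti} and Corollary~\ref{cor:rays} for modules, given Theorem~\ref{thm:lattice}]
Fix a prime $p$. After a shift of degrees, the degrees occurring in $U$ lie in $[0,\ell]$, where $\ell>m$ and $\ell+1$ is a power of $p$. Then every $\binom{\ell}{j}$ with $0\le j\le\ell$ is prime to $p$. Put $n=\ell-m$.

To a degree sequence $d=(d_0<\dots<d_m)$ in $[0,\ell]$, attach the root sequence
\[
f(d)=\{-j\mid 0\le j\le\ell,\ j\notin d\}.
\]
Then $t_{-i}(f(d))=-d_i$ for $0\le i\le m$. So $d\mapsto f(d)$ preserves the order, and it takes chains without gaps to chains without gaps. By \cite[Theorem 0.2]{ES}, $U$ is the union of the supports along a chain of degree sequences. Hence
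\[
\widehat U=\{(j-i,-j)\mid (i,j)\in U\}\cup\{(0,t)\mid t>0\}\cup\{(n,t)\mid t<-\ell\}
\]
is a cohomology shape on $\PP^n$. For $\gamma\in\Lambda_{\widehat U}$, define
\[
\Theta(\gamma)_{i,j}=\binom{\ell}{j}\gamma_{j-i,-j}\qquad(0\le j\le\ell).
\]
The polynomial $\sum_j(-1)^j\binom{\ell}{j}q(j)z^j$ is divisible by $(1-z)^m$ exactly when the function $q$ on $\{0,\dots,\ell\}$ is a polynomial of degree at most $n$. If such a polynomial has $p$-integral values on this set, then it has $p$-integral values on $\ZZ$. Therefore $\Theta$ induces an isomorphism $\Lambda_{\widehat U}\otimes\ZZ_{(p)}\to\Lambda_U\otimes\ZZ_{(p)}$.

We claim that $\Theta(\gamma(V))$ is a Betti table whenever $V$ is a bundle with table supported in $\widehat U$. Let $y_0,\dots,y_n$ be coordinates on $\PP^n$. On $\operatorname{Spec}S\times\PP^n$, let $\mathcal K$ be the Koszul complex of the $\ell$ forms $\sum_{a+b=k}x_ay_b$, for $1\le k\le\ell$. These are the coefficients of a product of two polynomials, so they have no common zero with $x\ne0$. Thus $\RG(\mathcal K\otimes V)$ is a complex of graded $S$-modules with finite length homology. Let $F$ be a minimal free complex representing it. Setting $x=0$ shows that $F_i$ has $\binom{\ell}{j}\dim\Hs^{j-i}(V(-j))$ generators of degree $j$. In particular, $F$ lies in homological degrees $0,\dots,m$, so it is a resolution by the acyclicity lemma. This proves the claim.

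By Theorem~\ref{thm:lattice}, the Betti tables supported in $U$ generate $\Lambda_U$ after localization at $p$. Since $p$ was arbitrary, they generate $\Lambda_U$. The table $\beta_0$ is found as in Section~\ref{sec:shapes}, using pure resolutions in place of supernatural bundles. Finally, $\Theta$ takes $\gamma_{f(d)}$ to a pure table of type $d$, and it takes interior points of $C_{\widehat U}$ to interior points of $C_U$. So a table without gaps is interior to the cone of its own shape, and the corollary follows as before.
\end{proof}

\section{Line bundles on a product of projective lines}\label{sec:product}

Fix integers $a=(a_1<\dots<a_n)$, and let $X=(\PP^1)^n$. Let $\cZ$ be the set of line bundles $\cO(z)$ with $z$ a permutation of $a$. Let $\cT\subset\D^b(X)$ be the thick subcategory that they generate, and let $\cQ$ be the idempotent completion of the Verdier quotient $\D^b(X)/\cT$. With $e_j$ the $j$th unit vector, put
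\[
L_j=\cO(a+e_j),\qquad h_j(Y)=\RG\bigl(X,\,Y\otimes\cO(-a_j-1,\dots,-a_j-1)\bigr).
\]
By the K\"unneth formula, $h_j$ vanishes on $\cZ$ and on $L_i$ for $i\ne j$. In particular, it is defined on $\cQ$. The complex $h_j(L_j)$ is a nonzero vector space $N_j$ placed in degree $j-1$.

\begin{thm}\label{thm:product}
The following hold in $\cQ$.
\begin{enumerate}
\item[(i)] The objects $L_1,\dots,L_n$ generate $\cQ$ as a thick subcategory.
\item[(ii)] $\Hom(L_i,L_j[s])=0$ for all $i,j$ and all $s>0$.
\item[(iii)] The map $\End(L_j)\to\End_\Bbbk(N_j)$ is surjective.
\item[(iv)] Let $l\ne j$ and $r\ge1$. Every idempotent endomorphism of $N_j^r$ is induced by some $\varepsilon\in\End(L_j^r)$ such that $\varepsilon-\varepsilon^2$ factors through a sum of copies of $L_l$.
\end{enumerate}
\end{thm}

The proof is by induction on $n$. A prime will mark the data attached to $a$ with one entry deleted, on the product $X'$ of the remaining factors.

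We use two facts about $\PP^1$. First, any two distinct line bundles generate $\D^b(\PP^1)$ as a thick subcategory. Second, Beilinson's resolution gives
\begin{equation}\label{eq:P1}
W\cong\cO(b+1)\otimes\RG(W(-b-1))\qquad\text{in }\D^b(\PP^1)/\langle\cO(b)\rangle.
\end{equation}
These facts settle the case $n=1$.

\begin{lemma}\label{lem:type}
Let $x$ be obtained from a permutation of $a$ by changing the entry $a_j$ to some $c\ne a_j$. In $\cQ$, a nonzero direct sum of copies of $\cO(x)$ is isomorphic to a sum of copies of $L_j$ if $c>a_j$, and of $L_j[-1]$ if $c<a_j$.
\end{lemma}

\begin{proof}
For a permutation $z$, let $L_{j,z}$ be the line bundle obtained by changing $a_j$ to $a_j+1$ in $z$. By \eqref{eq:P1}, $\cO(x)$ is a sum of $|c-a_j|$ copies of $L_{j,z}$ or $L_{j,z}[-1]$, according to the sign of $c-a_j$. Let $z'$ be $z$ with the entries $a_j$ and $a_l$ exchanged. Changing $a_j$ to $a_l$ in $z$ and in $z'$ gives the same vector. So $L_{j,z}^{g}\cong L_{j,z'}^{g}$, where $g=|a_l-a_j|$. These exchanges generate the symmetric group.
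\end{proof}

For (ii) we need a regularity bound. Let $R=\bigoplus_{Z,Z'\in\cZ}\Ext^*(Z,Z')$. This graded algebra has $R_0=\Bbbk^{n!}$, because all permutations of $a$ have the same sum. For $x\in\ZZ^n$, put
\[
M_x=\bigoplus_{Z\in\cZ}\Ext^*(\cO(x),Z),\qquad
u(x)=\max_{0\le j\le n}\bigl(\#\{i\mid x_i>a_j\}-(n-j)\bigr),
\]
where $a_0=-\infty$. Raising one coordinate of $x$ by $1$ raises $u(x)$ by at most $1$. Note that $u(a+e_j)=1$.

\begin{lemma}\label{lem:reg}
The space $\Tor_k^R(R_0,M_x)$ vanishes in degrees greater than $u(x)+k$.
\end{lemma}

\begin{proof}
If $x$ is a permutation of $a$, then $M_x$ is projective and generated in degree $0=u(x)$. For every other $x$, we construct an exact sequence
\[
\cdots\to F_2\to F_1\to M_x\to0
\]
with two properties. Each $F_p$ is a finite sum of modules $M_y(-s)$ with $u(y)+s\le u(x)+p-1$. Each $y$ occurring in $F_1$ precedes $x$ in the lexicographic order on the pairs $\bigl(u(x),\sum_i\max(a_n+1-x_i,0)\bigr)$. Since $\Tor_k(R_0,M_x)$ is filtered by subquotients of the $\Tor_{k-p+1}(R_0,F_p)$, the lemma then follows by induction on $k$ and on this pair.

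On $\PP^1$, consider the triangle
\begin{equation}\label{eq:euler}
\cO(c)\to\cO(c+1)^2\to\cO(c+2)\to\cO(c)[1].
\end{equation}
Its last map induces zero on $\Ext^*(-,\cO(b))$ unless $b=c$. After permuting the factors, we are in one of three cases. In each, exactness is checked on every $Z\in\cZ$ by the K\"unneth formula.

\emph{Case 1: $x_1<a_n$ is not an entry of $a$.} Then \eqref{eq:euler} gives an exact sequence
\[
0\to M_{x+2e_1}\to M_{x+e_1}^2\to M_x\to0,
\]
and $u(x+e_1)=u(x)$.

\emph{Case 2: $x_1>a_n$.} Put $g=x_1-a_1$. Let $y$ and $y'$ be obtained from $x$ by replacing $x_1$ with $a_1-1$ and with $a_1$, respectively. The exact sequence $0\to\cO(a_1-1)^g\to\cO(a_1)^{g+1}\to\cO(x_1)\to0$ gives
\[
0\to M_{y'}(-1)^{g+1}\to M_y(-1)^g\to M_x\to0,
\]
and $u(y)=u(y')=u(x)-1$.

\emph{Case 3: $x_1=x_2=a_j$.} Extend \eqref{eq:euler}, with $c=a_j$, to the right by shifts. Its term of index $3s+r$ is a sum of copies of $\cO(c+r)[s]$, for $r\in\{0,1,2\}$. Applying $\Ext^*(-,\cO(b))$ gives a resolution of a space that vanishes unless $b=c$. Take the tensor product of two such complexes, in the first two factors. The result is exact on each $\cO(z)\in\cZ$, since $z_1\ne z_2$. Its term of index $0$ is $M_x$. Its term $F_p$ is a sum of modules
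\[
M_{x+r_1e_1+r_2e_2}(-s_1-s_2),\qquad 3(s_1+s_2)+r_1+r_2=p.
\]
At least two more coordinates of $x$ exceed $a_{j-1}$ than exceed $a_j$. Hence $u(x+e_1)=u(x+e_2)=u(x)$, and the required bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}(i) and (ii)]
Let $n\ge2$. By Lemma~\ref{lem:type} and induction, the thick subcategory generated by $\cZ$ and the $L_i$ contains $\cO(a_j)\boxtimes\D^b(X')$ for every $j$. Two values of $j$ suffice to give (i).

For (ii), we first build a tower
\[
L_i=Y_0\leftarrow Y_1\leftarrow Y_2\leftarrow\cdots.
\]
Choose a map $Y_k\to W_k$ to a finite sum of shifts of objects of $\cZ$ that induces a projective cover of the $R$-module $\bigoplus_Z\Ext^*(Y_k,Z)$. Let $Y_{k+1}$ be its fiber. The module attached to $Y_{k+1}$ is the syzygy of the one attached to $Y_k$, with degrees lowered by $1$. By Lemma~\ref{lem:reg}, each $W_k$ is therefore a sum of objects $Z[t]$ with $t\le1$. The maps of the tower induce zero on $\Ext^*(-,Z)$ for $Z\in\cZ$. By d\'evissage, any map from $L_i$ to an object of $\cT$ vanishes on $Y_k$ for $k\gg0$. Hence every morphism $L_i\to L_j[s]$ in $\cQ$ is represented by a map $Y_k\to L_j[s]$.

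Choose $l\ne j$, and separate the $l$th factor, so that $L_j=\cO(a_l)\boxtimes L'_j$. Define a cohomological functor on $\D^b(X)$ by
\[
\Phi^s(Y)=\varinjlim\Hom\bigl(Y,\ \cO(a_l)\boxtimes W[s]\bigr),
\]
where the limit is over the maps $L'_j\to W$ with cone in $\cT'$. By the K\"unneth formula,
\[
\Phi^*(\cO(c)\boxtimes Y')=\Hs^*(\cO(a_l-c))\otimes\Hom^*_{\cQ'}(Y',L'_j).
\]
We claim that $\Phi^s$ vanishes on $L_i$ and on $\cZ$ for $s>0$. For $L_i$, the factor $Y'$ is either $L'_i$ or an object of $\cZ'$, so this follows by induction. Now let $\cO(a_r)\boxtimes Y'$ belong to $\cZ$. If $r=l$, then $Y'\in\cZ'$. If $r<l$, then $\Hs^*(\cO(a_l-a_r))$ lies in degree $0$, and Lemma~\ref{lem:type} compares $Y'$ with $L'_r$. If $r>l$, then it lies in degree $1$, and the lemma compares $Y'$ with $L'_r[-1]$. In each case the claim follows by induction.

For $s>0$ we get $\Phi^{s+1}(W_k)=0$, so $\Phi^s(Y_k)\to\Phi^s(Y_{k+1})$ is surjective. Thus $\Phi^s(Y_k)=0$ for all $k$. Any map $Y_k\to L_j[s]$ is therefore killed by some map $L_j\to\cO(a_l)\boxtimes W$, and the latter is invertible in $\cQ$.
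\end{proof}

Let $\cG\subset\cQ$ consist of the direct summands of finite sums of the $L_j$. Write $\mathcal A*\mathcal B$ for the objects $Y$ that fit in a triangle $A\to Y\to B$ with $A\in\mathcal A$ and $B\in\mathcal B$. By (i), (ii) and \cite[Theorem 4.3.2]{Bondarko}, every object of $\cQ$ lies in
\begin{equation}\label{eq:weights}
\cG[-c]*\cG[-c+1]*\dots*\cG[-b]
\end{equation}
for some $b\le c$, and these subcategories are closed under extensions. The same holds for the thick subcategory generated by a single $L_l$. Let $\cQ_l$ be the quotient of $\cQ$ by that subcategory. The next lemma is a form of silting reduction; compare \cite{IY}.

\begin{lemma}\label{lem:reduction}
For $P,P'\in\cG$, the map $\Hom_\cQ(P,P')\to\Hom_{\cQ_l}(P,P')$ is surjective. Its kernel consists of the maps that factor through a sum of copies of $L_l$.
\end{lemma}

\begin{proof}
Let $Y$ lie in the thick subcategory generated by $L_l$. By \eqref{eq:weights} and (ii), every map $P\to Y$ factors through a truncation $Y_0\to Y$ built from summands of sums of the $L_l[-k]$ with $k\ge0$. Again by (ii), $\Hom(Y_0,P'[1])=0$, and every map $Y_0\to P'$ factors through the piece with $k=0$. This gives the kernel.

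Now represent a morphism of $\cQ_l$ by $g\colon P\to Y'$ and a map $P'\to Y'$ with cone $Y$. The map $Y_0\to Y$ lifts to $Y'$. Subtract the resulting composite $P\to Y_0\to Y'$ from $g$. This does not change the morphism in $\cQ_l$, and the difference lifts to $P'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}(iii) and (iv)]
Let $n\ge2$ and $l\ne j$. By Lemma~\ref{lem:reduction}, it suffices to show that the map of $\Bbbk$-algebras $\End_{\cQ_l}(L_j)\to\End_\Bbbk(N_j)$ has a section.

Separate the $l$th factor, so that $L_j=L'_j\boxtimes\cO(a_l)$. By Lemma~\ref{lem:type}, the objects $Z'\boxtimes\cO(c)$ with $Z'\in\cZ'$ vanish in $\cQ_l$. So $\boxtimes$ induces a functor
\[
(\D^b(X')/\cT')\times\D^b(\PP^1)\to\cQ_l.
\]
The same lemma shows that
\begin{equation}\label{eq:vanish}
L'_i\boxtimes\cO(a_i)=0\quad\text{in }\cQ_l,\qquad\text{for all } i\ne l.
\end{equation}
Taking $i=j$ and using \eqref{eq:P1}, we see that $L_j$ is a sum of copies of one shift of $L''=L'_j\boxtimes\cO(a_j+1)$. It is thus enough to find a section for $L''$, whose cohomology under $h_j$ is $N'_j$. For $n=2$ this space has dimension one, and we are done.

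For $n\ge3$, choose $i\notin\{j,l\}$. By induction, there is a section with values in $\End_{\cQ'_i}(L'_j)$. Let $\Gamma\subset\End_{\cQ'}(L'_j)$ be the preimage of its image. By Lemma~\ref{lem:reduction}, $\Gamma$ maps onto $\End_\Bbbk(N'_j)$, and each $\xi$ in the kernel factors through a sum of copies of $L'_i$. By \eqref{eq:vanish}, $\xi\boxtimes\id_W$ is zero for $W=\cO(a_i)$ and for $W=\cO(a_j)$. The objects $W$ for which $\xi\boxtimes\id_W$ is nilpotent form a thick subcategory, so they include $\cO(a_j+1)$. Hence the image of $\Gamma$ in $\End_{\cQ_l}(L'')$ maps onto $\End_\Bbbk(N'_j)$ with nil kernel. Matrix units lift modulo a nil ideal, and this gives the section.
\end{proof}

\section{Construction of morphisms modulo supernatural bundles}\label{sec:morphisms}

Fix a root sequence $f$. For $V\in\D$, $t\in f$ and $\nu\in\ZZ$, put
\[
\Hs^\nu_t(V)=\Hs^{i_f(t)+\nu}(V(t)),\qquad \Hs^\nu_f(V)=\bigoplus_{t\in f}\Hs^\nu_t(V).
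\]
The \defi{weights} of $V$ are the $\nu$ with $\Hs^\nu_f(V)\ne0$. Linear maps between the spaces $\Hs^\nu_f$ are always required to preserve the grading by $t$. Let $T_f\subset\D$ consist of the objects with no weights, and let $Q_f=\D/T_f$. The functors $\Hs^\nu_f$ are defined on $Q_f$, and together they detect isomorphisms.

As in \cite[\S6]{BEKS}, let $\pi\colon X\to\PP^n$ be the finite map given by the elementary symmetric multilinear forms. It satisfies $\pi^*\cO(1)=\cO(1,\dots,1)$. Put $a_j=-f_j-1$. For $t=f_j$, define
\[
E=\pi_*\cO(a),\qquad K_t=\pi_*\cO(a+e_j),\qquad K_t^+=\pi_*\cO(a-e_j).
\]
Then $E$ is supernatural of type $f$. Outside column $t$, the tables of $K_t$ and $K_t^+$ are supported in $\supp f$. In column $t$ they have one nonzero entry each, of weight $0$ for $K_t$ and of weight $1$ for $K_t^+$. The sequence $0\to K_t^+\to E^2\to K_t\to0$ gives a morphism
\begin{equation}\label{eq:connect}
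K_t\to K_t^+[1]
\end{equation}
that is an isomorphism on $\Hs^0_t$. A \defi{standard sum} is a finite direct sum of bundles $K_t$.

\begin{thm}\label{thm:lift}
\begin{enumerate}
\item[(i)] Let $V$ have weights $\ge0$, and let $W$ have weights $\le0$. Every linear map $\Hs^0_f(V)\to\Hs^0_f(W)$ is induced by a morphism $V\to W$ in $Q_f$.
\item[(ii)] Let $\alpha\in f$, and let $K$ be a standard sum not involving $K_\alpha$. Every idempotent endomorphism of $\Hs^0_f(K)$ is induced by some $\varepsilon\in\End_{Q_f}(K)$ such that $\varepsilon-\varepsilon^2$ factors through a sum of copies of $K_\alpha$.
\end{enumerate}
\end{thm}

\begin{proof}
Pushing forward gives a functor from $\cQ$ to the idempotent completion of $Q_f$, and $h_j(Y)=\RG((\pi_*Y)(f_j))$. So (ii) follows from Theorem~\ref{thm:product}(iv).

For $Y\in\cQ$, write $\Hs^\nu(Y)=\Hs^\nu_f(\pi_*Y)$. Call a morphism of $\cQ$ an \emph{equivalence} if it is an isomorphism on every $\Hs^\nu$. Its pushforward is then invertible. Indeed, if $B$ is the cone of the pushforward, then $B\oplus B[1]$ lies in $Q_f$ and has no weights. By Theorem~\ref{thm:product}(iii), every linear map $\Hs^0(P)\to\Hs^0(P')$ with $P,P'\in\cG$ is induced by a morphism. Let $\cQ^{\ge b}$ be the union of the subcategories \eqref{eq:weights} over all $c$, and define $\cQ^{\le c}$ similarly.

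We claim that if $Y$ has weights $\ge0$, then there is an equivalence $Y'\to Y$ with $Y'\in\cQ^{\ge0}$. Suppose $Y\in\cQ^{\ge b}$ with $b<0$. Choose a triangle
\[
P[-b-1]\xrightarrow{\ \delta\ }Y_1\to Y\to P[-b],\qquad P\in\cG,\quad Y_1\in\cQ^{\ge b+1}.
\]
Since $\Hs^b(Y)=0$, the map $\delta$ is injective on $\Hs^{b+1}$. There is also a map $Y_1\to P'[-b-1]$, with $P'\in\cG$, that is injective on $\Hs^{b+1}$. Composing it with a suitable map $P'\to P$ gives $\rho\colon Y_1\to P[-b-1]$ such that $\rho\delta$ induces the identity on $\Hs^{b+1}$. The fiber of $\rho$ lies in $\cQ^{\ge b+1}$, and its map to $Y$ is an equivalence. Repeating this proves the claim. Dually, an object of weights $\le0$ has an equivalence to an object of $\cQ^{\le0}$.

For $Y\in\cQ^{\ge0}$ and $Y'\in\cQ^{\le0}$, there are maps $Y\to P$ and $P'\to Y'$, with $P,P'\in\cG$, that are respectively injective and surjective on $\Hs^0$. So every linear map $\Hs^0(Y)\to\Hs^0(Y')$ is induced by a morphism. This proves (i) when $V$ and $W$ are pushforwards from $X$.

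Finally, $\pi_*\cO(0,1,\dots,n-1)$ is a trivial bundle of rank $n!$; compare \cite[\S6]{BEKS}. By the projection formula, $V^{n!}$ and $W^{n!}$ are pushforwards. We obtain (i) by composing with an inclusion $V\to V^{n!}$ and a projection $W^{n!}\to W$.
\end{proof}

We next turn morphisms of $Q_f$ into maps of sheaves, keeping track of tables. We write $\tau^{\le0}$ and $\tau^{\ge1}$ for the usual truncations in $\D$.

\begin{lemma}\label{lem:truncate}
If $W$ has weights $\le0$, then $\tau^{\ge1}W\in T_f$, and $\Hs^i((\tau^{\le0}W)(t))=0$ whenever $i>i_f(t)$. Moreover, every nonzero cohomology sheaf of an object of $T_f$ is supernatural of type $f$.
\end{lemma}

\begin{proof}
We use Tate resolutions \cite[\S4]{EFS}. The Bernstein--Gel'fand--Gel'fand correspondence identifies $\D$ with the homotopy category of acyclic complexes of finitely generated graded free modules over an exterior algebra. Free modules over this algebra are also injective. In the minimal complex $T(W)$ attached to $W$, the term of degree $e$ has a summand generated by $\Hs^i(W(t))$ for each $(i,t)$ with $i+t=e$. A homomorphism can map the summand for $(i,t)$ to the summand for $(i',t')$ only if $t'\ge t$. For the differential we have $t'>t$, and by minimality it is nonzero on every nonzero summand.

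Call $i-i_f(t)$ the \emph{excess} of $(i,t)$. Along a component of the differential, the excess changes by
\[
1-(t'-t)+\#\bigl(f\cap(t,t']\bigr),
\]
which is at most $0$ unless $t'\in f$. In the columns of $f$, all summands of $T(W)$ have excess $\le0$. Hence the summands of excess $\le0$ form a subcomplex $T'$. Put $T''=T(W)/T'$.

Let $A=\tau^{\le0}W$ and $B=(\tau^{\le-1}(W^\vee))^\vee$, where $(-)^\vee$ is the derived dual. Then $B$ lies in degrees $\ge1$, so the composite $A\to W\to B$ vanishes. For $t\ll0$, Serre duality shows that $\Hs^i(B(t))$ equals $\Hs^i(W(t))$ if $i>n$, and is zero otherwise. So $T(W)\to T(B)$ identifies $T''$ with $T(B)$ in degrees $e\ll0$. Extend the inverse of this identification to a chain map $T(B)\to T''$. The natural map $T(A)\to T''$ agrees in low degrees with the composite through $T(B)$, so the two are homotopic. Hence it is null-homotopic.

Therefore $T(A)\to T(W)$ is homotopic to a map $g\colon T(A)\to T'$. Homotopic maps of minimal complexes agree on generators, so $g$ is an isomorphism in degrees $e\gg0$. Extend its inverse to a chain map $T'\to T(A)$. The composite with $g$ is the identity in high degrees, so it is homotopic to the identity. Thus $g$ is injective on generators. In other words, $\Hs^i(A(t))\to\Hs^i(W(t))$ is injective, and its source vanishes in positions of positive excess.

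It follows that $\tau^{\ge1}W$ has weights $\le0$. Suppose it had a nonzero entry in a column of $f$. Following the differential of its Tate resolution, we would reach a nonzero entry of excess $\le0$ in a column $t\gg0$. This is impossible for a complex in degrees $\ge1$, so $\tau^{\ge1}W\in T_f$.

Applying this to the shifts of an object of $T_f$ shows that its cohomology sheaves lie in $T_f$. A sheaf in $T_f$ has no entry of positive excess, by the first assertion. An entry of negative excess would lead, along the differential, to an entry in a negative row. So its table is supported in $\supp f$, and it is a multiple of $\gamma_f$.
\end{proof}

Write $\kappa(i,t)=[i,t]+[i+1,t]$ for a consecutive cancellation.

\begin{lemma}\label{lem:roof}
Let $V$ be a sheaf of weights $\le0$, and let $W\in\D$ lie in degrees $\ge0$. Every morphism $V\to W$ in $Q_f$ is represented by maps $V\leftarrow\widetilde V\to W$ in $\D$, where $\widetilde V$ is a sheaf and $\widetilde V\to V$ has kernel $E^0$ and cokernel $E^1$ in $T_f$. Moreover,
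\[
\gamma(\widetilde V)=\gamma(V)+\gamma(E^0)-\gamma(E^1)-\sum_{t\notin f}c_t\,\kappa(i_f(t)-1,t),
\]
where $c_t\ge0$, and $c_t=0$ unless $\Hs^{i_f(t)-1}(V(t))\ne0$.
\end{lemma}

\begin{proof}
Start with a representative $V\leftarrow V'\to W$ whose first map has cone in $T_f$. By Lemma~\ref{lem:truncate}, we may replace $V'$ by $\tau^{\le0}V'$. The negative cohomology sheaves of $V'$ are cohomology sheaves of that cone, so they lie in $T_f$. Both maps factor through $\widetilde V=\mathcal H^0(V')$. The cone of $\widetilde V\to V$ lies in $T_f$, and hence so do $E^0$ and $E^1$.

The image $V_0\subset V$ is a sheaf of weights $\le0$, so it has no entries of positive excess. Thus the connecting maps of $0\to V_0\to V\to E^1\to0$ vanish, and $\gamma(V_0)=\gamma(V)-\gamma(E^1)$. The $c_t$ are the ranks of the connecting maps of $0\to E^0\to\widetilde V\to V_0\to0$.
\end{proof}

The following proposition will start the induction in Section~\ref{sec:bundles}.

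\begin{prop}\label{prop:base}
\begin{enumerate}
\item[(i)] The Hilbert polynomials of the supernatural bundles of type $f$ generate $\Int_n\cap\,\QQ P_f$.
\item[(ii)] The Hilbert polynomials of the bundles with tables supported in $\{(i_f(t),t)\mid t\in\ZZ\}$ generate $\Int_n$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Call an object \emph{balanced} if it has no nonzero weight. Suppose the largest weight of $W$ is $b>0$. By Theorem~\ref{thm:lift}(i), some standard sum $K$ has a morphism $K[-b]\to W$ in $Q_f$ that is surjective on $\Hs^b_f$. Its cone has weights $<b$. Negative weights are removed in the same way, by taking fibers of maps to shifts of standard sums. Standard sums and objects of $T_f$ are balanced, so every class in $K_0(\PP^n)$ is a difference $[W]-[W']$ of balanced objects.

If this class vanishes at the roots of $f$, then $\Hs^0_f(W)\cong\Hs^0_f(W')$. By Theorem~\ref{thm:lift}(i), $W$ and $W'$ are isomorphic in $Q_f$. So the class comes from $T_f$, and we conclude by Lemma~\ref{lem:truncate}.

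(ii) The polynomials $b_c(t)=\frac1{n!}\prod_{j=1}^n(t-c-j)$, for $c\in\ZZ$, generate $\Int_n$. Fix $c$ and a prime $p$. Write $n!=vp^w$ with $p\nmid v$, and put $q=p^{w+1}$ and $k=q+1$. Choose integers $g_j\equiv c+j\pmod q$ with $k(f_j-1)<g_j<kf_j$. Then $g$ is a root sequence, and $i_g(kt)=i_f(t)$ for all $t$. The polynomial $B=p^{-w}P_g$ satisfies
\[
B(t)\equiv B(kt)\equiv v\,b_c(t)\pmod{p\ZZ[t]}.
\]
In particular $B\in\Int_n$. By (i), it is an integer combination of Hilbert polynomials of supernatural bundles of type $g$. Push these bundles forward along the map $\PP^n\to\PP^n$ that raises the coordinates to the $k$th power. The resulting bundles have tables with the required support, and the same combination of their Hilbert polynomials is $B(kt)$. So the group in question surjects onto $\Int_n/p\Int_n$ for every $p$.
\end{proof}

\section{Construction of bundles of a given shape}\label{sec:bundles}

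We now prove Theorem~\ref{thm:lattice}. Fix a chain as in \eqref{eq:chain}, and let $G\subset\Lambda_U$ be the group generated by the tables of bundles supported in $U$. It contains the table of every supernatural bundle of any type $f^s$. The argument has three steps.
\begin{enumerate}
\item[(1)] Show that $G$ contains all consecutive cancellations within $U$.
\item[(2)] Allow sheaves to have extra cohomology at the roots of $f^s$, and move this extra cohomology from $f^s$ to $f^{s+1}$.
\item[(3)] Cancel the extra cohomology at the end of the chain.
\end{enumerate}

\begin{lemma}\label{lem:cancel}
If $(i,t)$ and $(i+1,t)$ lie in $U$, then $\kappa(i,t)\in G$.
\end{lemma}

\begin{proof}
Along the chain, $i_{f^s}(t)$ increases by at most one at each step. Let $f$ be the member just before it passes from $i$ to $i+1$. Then $t\in f$ and $i_f(t)=i$, so $K_t$ and $K_t^+$ have tables supported in $U$.

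For $r\in\{0,1\}$, Theorem~\ref{thm:lift}(i) gives an endomorphism of $K_t$ in $Q_f$ that has rank $r$ on $\Hs^0_t$. Represent it by a map $\widetilde K_t\to K_t$ as in Lemma~\ref{lem:roof}; here all the $c_t$ vanish. Composing with \eqref{eq:connect} defines an extension of $\widetilde K_t$ by $K_t^+$. Its table is supported in $U$, and it equals $\gamma(K_t)+\gamma(K_t^+)-r\kappa(i,t)$ up to tables of supernatural bundles of type $f$. Subtract the case $r=1$ from the case $r=0$.
\end{proof}

\begin{definition}
Let $f=f^s$. A \defi{marked sheaf} for $f$ is a sheaf $V$ of weights $\le0$, together with a morphism $\mu\colon V\to K$ in $Q_f$ to a standard sum, subject to the following condition. If $\sigma_t$ is the rank of $\Hs^0_t(\mu)$, then the array
\[
\lambda=\gamma(V)-\sum_{t\in f}\sigma_t\,[i_f(t),t]
\]
is supported in $U$. The \defi{class} of the marked sheaf is the pair $(\lambda,\sigma)$. Let $G_s$ be the group generated by these classes and by the pairs $(\lambda,0)$ with $\lambda\in G$.
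\end{definition}

Classes add under direct sums. We will use the following computation twice. Let $V$ be a marked sheaf for $f$, and let $\widetilde V\to V$ be as in Lemma~\ref{lem:roof}. Let $C$ be a sum of bundles $K_t^+$, and consider an extension $0\to C\to V_1\to\widetilde V\to0$. Write $r_t$ for the rank of the connecting map $\Hs^0_t(\widetilde V)\to\Hs^1_t(C)$. Outside the columns of $f$, the table of $V_1$ is supported in $U$, and every cancellation there involves two positions of $U$. So Lemma~\ref{lem:cancel} gives
\begin{equation}\label{eq:glue}
\gamma(V_1)\equiv\gamma(V)+\gamma(C)-\sum_{t\in f}r_t\,\kappa(i_f(t),t)\pmod G.
\end{equation}

Let the step from $f=f^s$ to $f'=f^{s+1}$ replace $\alpha$ by $\beta$. Call a common root $t$ \emph{inner} if $\alpha<t<\beta$, and \emph{outer} otherwise. Define
\[
\vartheta(\lambda,\sigma)=\bigl(\lambda-\sigma_\alpha[i_f(\alpha)+1,\alpha],\ \sigma'\bigr),\qquad
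\sigma'_t=\begin{cases}-\sigma_t& t\text{ inner},\\ \sigma_t& t\text{ outer},\\ 0&t=\beta.\end{cases}
\]
Thus $\vartheta$ cancels the marked entries in the columns $\alpha\le t<\beta$ against the next row.

\begin{prop}\label{prop:transport}
We have $\vartheta(G_s)\subset G_{s+1}$. In addition, $G_{s+1}$ contains the pair $(-[i_f(\beta),\beta],\,e_\beta)$, where $e_\beta$ is the unit vector at the root $\beta$.
\end{prop}

\begin{example}
Take $n=2$ and the chain
\[
(0,-1)\to(1,-1)\to(1,0)\to(2,1)\to(3,1)\to(3,2).
\]
In column $1$, the shape contains $(0,1)$ and $(2,1)$, but not $(1,1)$. The array $[2,1]-[0,1]$ lies in $\Lambda_U$, and Lemma~\ref{lem:cancel} says nothing about it. The first step of the chain supplies the pair $(-[0,1],e_1)$. The root $1$ is inner for the third step, which turns this pair into $(-[0,1],-e_1)$. The marked entry now occupies the forbidden position $(1,1)$. The last step has $\alpha=1$, and it produces $([2,1]-[0,1],0)$.
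\end{example}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
Relative to $f'$, a supernatural bundle of type $f$ has only the weight $0$, which occurs in column $\beta$. By Theorem~\ref{thm:lift}(i), it has markings of rank $0$ and of rank $1$ there. The difference of their classes gives the second assertion.

The map $\vartheta$ fixes $G$, so it remains to treat the class $(\lambda,\sigma)$ of a marked sheaf $\mu\colon V\to K$. Until further notice, weights are taken relative to $f$.

\emph{Making the marking exact.} Write $K=K^\circ\oplus K_\alpha^r$, where $K^\circ$ does not involve $K_\alpha$, and write $\mu=(\mu^\circ,\mu_\alpha)$. By Theorem~\ref{thm:lift}(ii), there is an $\varepsilon\in\End_{Q_f}(K^\circ)$ that induces a projection onto the image of $\Hs^0_f(\mu^\circ)$ and satisfies
\[
\varepsilon-\varepsilon^2=\xi_2\xi_1,\qquad K^\circ\xrightarrow{\ \xi_1\ }K_\alpha^c\xrightarrow{\ \xi_2\ }K^\circ.
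\]
Put $M=K^\circ\oplus K_\alpha^c\oplus K_\alpha^r$, and consider the morphisms
\[
V\xrightarrow{\ (\varepsilon\mu^\circ,\ \xi_1\mu^\circ,\ \mu_\alpha)\ }M\xrightarrow{\ (1-\varepsilon,\ -\xi_2,\ 0)\ }K^\circ.
\]
Their composite is zero in $Q_f$. For each root $t\ne\alpha$, the induced sequence on $\Hs^0_t$ is exact in the middle.

Represent the second morphism by $M\leftarrow\widetilde M\to K^\circ$ as in Lemma~\ref{lem:roof}, and let $F$ be the fiber of $\widetilde M\to K^\circ$. Then $F$ lies in degrees $\ge0$, and $\Hs^i(F(t))=0$ for all $t$ and all $i<i_f(t)$. The first morphism lifts to $F$ in $Q_f$. By Lemma~\ref{lem:roof}, the lift is represented by a map $\widetilde V\to F$. For each root $t\ne\alpha$, the map $\Hs^0_t(\widetilde V)\to\Hs^0_t(F)$ is surjective, and its target has dimension $\sigma_t$.

\emph{Forming the extension.} Let $K^\bullet$ be the sum of the summands $K_t$ of $K$ with $\alpha\le t<\beta$. Let $C$ be the corresponding sum of the $K_t^+$. The projection $M\to K^\bullet$ and the maps \eqref{eq:connect} give
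\[
\psi\colon F\to\widetilde M\to M\to K^\bullet\to C[1].
\]
It is injective on $\Hs^0_t$ for inner $t$. Let $F_1$ be the fiber of $\psi$, and let $V_1$ be the fiber of $\widetilde V\to F\to C[1]$. Then $V_1$ is an extension of $\widetilde V$ by $C$, and there is a map $V_1\to F_1$ compatible with the two triangles. In \eqref{eq:glue}, we have $r_t=\sigma_t$ for $\alpha\le t<\beta$, and $r_t=0$ at the outer roots.

\emph{Marking the extension.} We now take weights relative to $f'$. By Lemma~\ref{lem:truncate}, $V$ has no entries in rows $i>i_f(t)$. Together with the table of $C$, this shows that $V_1$ has weights $\le0$. We examine $V_1\to F_1$ at each root $t$ of $f'$, writing $i=i_f(t)$.

If $t$ is inner, then weight $0$ corresponds to row $i+1$. Since $\psi$ is injective on $\Hs^i(F(t))$, the complex $F_1(t)$ has no cohomology in rows $\le i$. The spaces $\Hs^i(\widetilde V(t))$ and $\Hs^i(F(t))$ have the same image in $\Hs^{i+1}(C(t))$. Hence $\Hs^{i+1}(V_1(t))$, which has dimension $\dim\Hs^{i+1}(C(t))-\sigma_t$, injects into $\Hs^{i+1}(F_1(t))$.

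If $t$ is outer, then $C(t)$ has no cohomology. So $F_1$ has no negative weights at $t$, and $V_1\to F_1$ has rank $\sigma_t$ in weight $0$.

If $t=\beta$, then neither $F(t)$ nor $C(t)$ has cohomology in rows $<i=i_{f'}(\beta)$. So $F_1$ has no negative weights at $\beta$.

Thus $F_1$ has weights $\ge0$. By Theorem~\ref{thm:lift}(i) for $f'$, there is a morphism from $F_1$ to a standard sum for $f'$ that is injective in weight $0$ at the roots other than $\beta$, and zero at $\beta$. Composing with $V_1\to F_1$ makes $V_1$ a marked sheaf for $f'$. Indeed, its entries in the positions $(i_f(t)+1,t)$ with $t$ inner are fully marked, and the position $(i_f(\alpha)+1,\alpha)$ lies in $\supp f'$.

The bundle $C$ has only the weight $0$ relative to $f'$. So it is also a marked sheaf for $f'$, with a marking that is injective at the inner roots and zero elsewhere. By \eqref{eq:glue}, the class of $V_1$ is congruent modulo $G$ to the sum of $\vartheta(\lambda,\sigma)$ and the class of $C$. Hence $\vartheta(\lambda,\sigma)\in G_{s+1}$.
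\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Put $U_s=\supp f^0\cup\dots\cup\supp f^s$. Call an integer pair $(\lambda,\sigma)$ \emph{admissible} for $f=f^s$ if $\lambda$ is supported in $U_s$ and the array $\lambda+\sum_t\sigma_t[i_f(t),t]$ has polynomial Euler characteristic of degree at most $n$. We show by induction on $s$ that $G_s$ contains all admissible pairs.

For $s=0$, the array has at most one entry in each column, so the pair is determined by its Euler characteristic. The bundles of Proposition~\ref{prop:base}(ii) have only the weight $0$, so they have markings that are injective on $\Hs^0_f$. Their classes generate the group of admissible pairs.

Now take an admissible pair for $f^{s+1}$. By the second assertion of Proposition~\ref{prop:transport}, we may assume that its marked entry at $\beta$ is zero. The only position of $U_{s+1}$ outside $U_s$ is $(i_f(\alpha)+1,\alpha)$. So the pair is the image under $\vartheta$ of an admissible pair for $f^s$, and it lies in $G_{s+1}$.

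Finally, let $f=f^N$ and $\lambda_0\in\Lambda_U$. Then $(\lambda_0,0)\in G_N$. So there are marked sheaves $V$ and $V'$, with classes $(\lambda,\sigma)$ and $(\lambda',\sigma)$, such that $\lambda_0\equiv\lambda-\lambda'\pmod G$. After adding the same number of copies of $V$ to both, we may assume that $\sigma_t=\dim\Hs^0_t(K')$ for all $t\in f$, where $K'$ is a standard sum.

By Theorem~\ref{thm:lift}(i), we can compose the marking of $V$ with a morphism to $K'$ so that the composite is surjective on $\Hs^0_f$. Represent it by $\widetilde V\to K'$ as in Lemma~\ref{lem:roof}. Let $C$ be the sum of the $K_t^+$ corresponding to $K'$, and let $V_1$ be the extension defined by $\widetilde V\to K'\to C[1]$. All marked entries of $V$ cancel against all entries of $C$ in the columns of $f$. So the table of $V_1$ is supported in $U$, and it belongs to $G$.

Let $\gamma^\circ$ be the part of $\gamma(C)$ outside the columns of $f$. Then \eqref{eq:glue} gives $\lambda+\gamma^\circ\in G$. The same argument for $V'$ gives $\lambda'+\gamma^\circ\in G$. Therefore $\lambda_0\in G$.
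\end{proof}

\section{Remarks on other tables}\label{sec:remarks}

Theorem~\ref{thm:betti} and Corollary~\ref{cor:rays} apply equally to Cohen--Macaulay modules of codimension $m$ over a larger polynomial ring, since one may adjoin variables to $S$. We do not treat modules that are not Cohen--Macaulay.

The monoid of Betti tables depends on the characteristic, as explained in the introduction of \cite{ES}. Theorem~\ref{thm:betti} shows that the group generated by the tables of a given shape does not. On a ray without gaps, the Betti tables over any two fields differ in only finitely many points.

Suppose the chain of a table has gaps. Cutting the chain at its gaps writes the table as a sum of tables without gaps. If each summand is integral, then Corollary~\ref{cor:rays} shows that all large multiples of the sum are realized. We do not prove a converse, so we do not determine the exact divisibility condition on every such ray. Our argument also gives no useful bound on $\beta_0$ or $\gamma_0$.

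\end{document}
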